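\documentclass[12pt]{amsart}

\usepackage[breaklinks]{hyperref}
\usepackage{fullpage}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\nm}[1]{\left\|#1\right\|_{L_2}}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{On the nonlinear Dvoretzky theorem in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2<p<\infty$, every compact $X\subset L_p$ has a subset of Hausdorff
dimension at least $(1-\e)\dim_H(X)$ and Euclidean distortion
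$O_p(\e^{-(1-1/p-2/p^2)})$. The exponent is optimal for $p\le 1+\sqrt5$.
For $X=\ell_p^n$ with $n$ large we find the exact order of the distortion for all
$1<p\le\infty$; for $\ell_\infty^n$ it is $1/\e$.
\end{abstract}

\maketitle

\noindent
The main result of this paper is a nonlinear Dvoretzky theorem for subsets of $L_p$.

\begin{theorem}\label{thm:main}
Let $2<p<\infty$, $\e\in(0,\frac12]$, and $\gamma=1-\frac1p-\frac2{p^2}$.
\begin{enumerate}[(a)]
\item Every compact $X\subset L_p$ has a subset $S$ with
$\dim_H(S)\ge(1-\e)\dim_H(X)$ and $c_2(S)\lesssim\e^{-\gamma}$.
Every finite $X\subset L_p$ has a subset $S$ with $|S|\ge|X|^{1-\e}$ and
$c_2(S)\lesssim\e^{-\gamma}$.
\item If $p\le1+\sqrt5$, the exponent $\gamma$ is optimal in both statements:
there are a compact $X\subset L_p$, and arbitrarily large finite $X\subset L_p$,
in which every subset $S$ of the dimension, respectively cardinality,
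required in (a) satisfies $c_2(S)\gtrsim(\e\log(1/\e))^{-\gamma}$.
\end{enumerate}
\end{theorem}

Here $\dim_H$ is Hausdorff dimension. We write $c_2(S)$ and $c_{\mathrm{UM}}(S)$
for the infimal bi-Lipschitz distortion of an embedding of $S$ into Hilbert space
and into an ultrametric space. Separable ultrametrics are isometric to subsets of
Hilbert space~\cite{VT}, so $c_2\le c_{\mathrm{UM}}$.
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$, and those denoted by
$C,C_0,C_1$, depend only on $p$.

For general metric spaces the right exponent is $1$. The upper bound is the
following theorem (see~\cite{Men} for a recent short proof).

\begin{theorem}[\cite{MN07,NT,MN13}]\label{thm:MN}
Let $\e\in(0,1)$. Every compact metric space $X$ has a subset $S$ with
$\dim_H(S)\ge(1-\e)\dim_H(X)$ and $c_{\mathrm{UM}}(S)\lesssim1/\e$. Every finite
metric space $X$ has a subset $S$ with $|S|\ge|X|^{1-\e}$ and
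$c_{\mathrm{UM}}(S)\lesssim1/\e$.
\end{theorem}

The linear Dvoretzky theorem improves in spaces of finite cotype, such as
$L_p$~\cite{FLM}, and Theorem~\ref{thm:main} is a nonlinear counterpart of this
fact. In $L_3$, for example, the exponent drops from $1$ to exactly $4/9$.
We know of no earlier bound better than $O(1/\e)$, uniform over $X\subset L_p$,
for any $p\neq2$. No such bound is possible for $c_{\mathrm{UM}}$: Lee, Mendel and
Moharrami~\cite{LMM} showed that Theorem~\ref{thm:MN} is tight in every
finite-dimensional normed space.

Their argument does not apply to $c_2$. As they point out, the examples that are
tight for Euclidean distortion come from expander graphs~\cite{BLMN,MN13}.
Our second theorem solves the Euclidean problem for the spaces $\ell_p^n$, $p>1$.
Set
\[ D_p(n,\e)=\inf\{c_2(S):\ S\subset\ell_p^n,\ \dim_H(S)\ge(1-\e)n\}. \]

\begin{theorem}\label{thm:lpn}
For $n\ge2$ and $\e\in(0,\frac12]$,
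\[
D_p(n,\e)\asymp
\begin{cases}
\min\{\e^{-(1-p/2)},\,n^{1/p-1/2}\}&\text{if }1<p\le2,\\
\min\{\e^{-(1-2/p)},\,n^{1/2-1/p}\}&\text{if }2\le p<\infty,
\end{cases}
\]
and $\min\{1/\e,\sqrt{n/\log n}\}\lesssim D_\infty(n,\e)\lesssim\min\{1/\e,\sqrt n\}$.
\end{theorem}

Thus $\ell_\infty^n$ is a tight example for the Euclidean form of
Theorem~\ref{thm:MN} once $n\ge\e^{-2}\log(1/\e)$. The upper bounds go beyond the
linear theory. For $p<2$ that theory supplies subspaces of codimension $\e n$ and
distortion $O(\sqrt{\log(1/\e)/\e})$~\cite{GG}, while for $2<p<\infty$ subspaces of
bounded distortion have dimension $O(n^{2/p})$~\cite{FLM}.
Note also that $\gamma=(1-\frac2p)(1+\frac1p)$, so in the range of
Theorem~\ref{thm:main}(b) the spaces $\ell_p^n$ are not the worst subsets of $L_p$.

The work closest to Theorem~\ref{thm:main}(a) is that of Naor and Ren~\cite{NR}.
They embed an entire $n$-point subset of $L_p$ into Hilbert space with distortion
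$(\log n)^{1/2+o(1)}$. Like them, and like~\cite{BG}, we use the Mazur map locally;
here it is modified so that many scales share a single weight.
The lower bound in Theorem~\ref{thm:lpn} starts from the volume growth of
neighborhoods, as in~\cite{LMM}. It continues with Ball's Markov chain
method~\cite{Ball}, which was applied to dense subsets of the cube in~\cite{BLMN},
and with a comparison of long and short steps modeled on metric cotype~\cite{MN08}.
The example in Theorem~\ref{thm:main}(b) is a high-dimensional relative of the
Laakso-type spaces of~\cite{Laa,BGN}. Its analysis rests on Claim~\ref{cl:flat}, a
quantitative differentiation theorem in the spirit of~\cite{Dor,HN} that holds
inside sets of exponentially small measure.

Throughout, $|x|$ is the norm of a vector in a Hilbert space, and $\|A\|$ and
$\hs{A}$ are the operator and Hilbert--Schmidt norms.

\section*{Proof of Theorem~\ref{thm:main}(a)}

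By Theorem~\ref{thm:MN}, it suffices to prove the following.

\begin{proposition}
If $2<p<\infty$ and $S\subset L_p$, then $c_2(S)\lesssim c_{\mathrm{UM}}(S)^\gamma$.
\end{proposition}

\begin{proof}
Since $c_2$ is determined by finite subsets, assume that $S$ is finite. Let $k$ be
a large integer and $\rho$ an ultrametric with
$\|x-y\|_p\le\rho(x,y)\le k\|x-y\|_p$ on $S$. We show that $c_2(S)\lesssim k^\gamma$.
Put
\[ \alpha=1-2/p,\qquad K=k^{\alpha/2},\qquad\theta=K/k. \]
For $j\in\Z$ choose a point in each closed $\rho$-ball of radius $2^{-j}$, and let
$\pi_j(x)$ be the point chosen in the ball containing $x$. Then
$\|x-\pi_j(x)\|_p\le2^{-j}$.

Fix $l\in\Z$ and consider the block of levels $lk\le j<(l+1)k$. For $x\in S$, a
point $\omega$ of the underlying measure space, and $\tau\in\R$, let
\[ v_j(\tau)=\bigl(2^j|\tau-\pi_j(x)(\omega)|\bigr)^p,\qquad
V_j=\sum_{i=lk}^jv_i,\qquad
\psi_j(x)(\omega)=\int_{\pi_j(x)(\omega)}^{x(\omega)}
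\bigl(V_j^\alpha-V_{j-1}^\alpha\bigr)^{1/2}d\tau . \]
By H\"older's inequality, $\psi_j(x)\in L_2$. We claim that if $J$ is in the block
and $\rho(x,y)\le2^{-J}$, then
\begin{equation}\label{eq:mazur}
2^{J(p-2)}\|x-y\|_p^p\lesssim\sum_{j=lk}^J\|\psi_j(x)-\psi_j(y)\|_2^2
\lesssim K^2\|x-y\|_p^2 .
\end{equation}
Indeed, $x$ and $y$ define the same functions $v_j$ for $j\le J$. Fix $\omega$, let
$I$ be the interval between $x(\omega)$ and $y(\omega)$, and let $V^*=\max_IV_J$.
Then
\[ \sum_{j=lk}^J|\psi_j(x)(\omega)-\psi_j(y)(\omega)|^2\asymp|I|^2(V^*)^\alpha. \]
The upper estimate follows by Cauchy--Schwarz and telescoping. For the lower one,
use that $V_j^\alpha-V_{j-1}^\alpha\ge\alpha v_j(V^*)^{\alpha-1}$ on $I$, that
$\int_I\sqrt{v_j}\gtrsim|I|\max_I\sqrt{v_j}$, and that $\sum_j\max_Iv_j\ge V^*$.
Now $V^*\ge(2^{J-1}|I|)^p$ gives the left inequality in~\eqref{eq:mazur}.
By convexity $V^*\le V_J(x(\omega))+V_J(y(\omega))$, so $\int V^*d\omega\le2k$,
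and H\"older's inequality gives the right one.

Let $\Theta$ be the Gaussian kernel map from $L_2$ to the unit sphere of a Hilbert
space, so that $|\Theta(a)-\Theta(b)|^2=2-2e^{-\|a-b\|_2^2}\asymp\min\{\|a-b\|_2^2,1\}$.
Define
\[ F_l(x)=\bigoplus_{j=lk}^{(l+1)k-1}\theta2^{-j}\,
\Theta\Bigl(\frac{\psi_j(x)}{\theta2^{-j}}\Bigr),\qquad
G_l(x)=\frac1k\sum_{i=(l+2)k}^{(l+3)k-1}F_l(\pi_i(x)). \]
Let $\iota$ be an isometric embedding of $(S,\rho)$ into Hilbert space, fix
$x_0\in S$, and set
\[ f=\theta\iota\oplus\bigoplus_{l\in\Z}\bigl(G_l-G_l(x_0)\bigr). \]

Fix distinct $x,y\in S$. Write $\delta=\|x-y\|_p$, and let $J_0$ be the largest
integer with $\rho(x,y)\le2^{-J_0}$, so that $2^{-J_0}\le2k\delta$.
The levels $j>J_0$ contribute $O(\theta2^{-J_0})=O(K\delta)$ to $|F_l(x)-F_l(y)|$.
Together with~\eqref{eq:mazur}, this shows that $F_l$ is $O(K)$-Lipschitz.
Since $\pi_i(x)=\pi_i(y)$ for $i\le J_0$,
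\[ |G_l(x)-G_l(y)|\lesssim K\Bigl(\delta+\frac1k\sum_{i>J_0}2^{-i}\Bigr)\lesssim K\delta . \]
This bound is needed for only three values of $l$, because the left side vanishes
when $(l+3)k\le J_0$ and is $O(\theta2^{-lk})$ when $lk>J_0$. Also
$\theta\rho(x,y)\le K\delta$. Hence $|f(x)-f(y)|\lesssim K\delta$.

If $\rho(x,y)\ge\theta^{-2/p}\delta$, the first summand of $f$ gives
$|f(x)-f(y)|\ge\theta^\alpha\delta$. Otherwise choose $J$ with
$\theta^{-2/p}\delta\le2^{-J}<2\theta^{-2/p}\delta$, and let $l$ be the index of
its block. By~\eqref{eq:mazur},
\[ |F_l(x)-F_l(y)|^2\gtrsim\min\{2^{J(p-2)}\delta^p,\ \theta^22^{-2J}\}
\asymp\theta^{2\alpha}\delta^2 . \]
On the other hand $|G_l-F_l|\lesssim K2^{-(l+2)k}\lesssim k2^{-k}\theta^\alpha\delta$
everywhere. As $k$ is large, $|f(x)-f(y)|\gtrsim\theta^\alpha\delta$ in this case
too. So $f$ has distortion $O(K\theta^{-\alpha})=O(k^\gamma)$.
\end{proof}

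\section*{Proof of Theorem~\ref{thm:lpn}}

In this section only, $\|x\|_p=(\frac1n\sum_i|x_i|^p)^{1/p}$. The first claim says
that a neighborhood whose volume grows slowly contains long axis-parallel segments.

\begin{claim}\label{cl:segments}
Let $V\subset\R^n$ be finite and nonempty, and put $U_w=V+(-w,w)^n$. Suppose that
$0<a<b$ and $\vol(U_b)\le(b/a)^{\delta n}\vol(U_a)$. Then there is $w\in[a,b]$ such
that, for independent uniform $x\in U_w$ and $i\in\{1,\dots,n\}$ and every $h\in\R$,
\[ \PP\bigl([x,x+he_i]\not\subset U_w\bigr)\le\delta|h|/w. \]
\end{claim}

\begin{proof}
The function $w\mapsto\vol(U_w)$ is continuous and piecewise polynomial. Except at
finitely many points, its derivative is the surface area of $U_w$. This area equals
$2\sum_iN_i$, where $N_i$ is the integral, over the lines parallel to $e_i$, of the
number of components of $U_w$ on the line. So for some $w\in[a,b]$ we have
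$2\sum_iN_i\le\delta n\vol(U_w)/w$. The points $x\in U_w$ with
$[x,x+he_i]\not\subset U_w$ have volume at most $|h|N_i$.
\end{proof}

\begin{claim}\label{cl:delete}
Let $1<p\le\infty$, $r=\min\{p,2\}$, $\eta\in(0,1)$ and $\delta>0$. Every finite
$W\subset\R^n$ has a subset of size at least $e^{-C\eta n-1}|W|$ in which
$\|x-y\|_r\le\delta$ implies $\|x-y\|_\infty\le2\delta/\eta$.
\end{claim}

\begin{proof}
We use a variant of the random fragmentation of~\cite{MN07,NT}. Rescale so that
$\delta=\eta$. Let $\kappa=r/(r-1)$ and $\lambda=\eta^{1-r}$, and let $\phi$ be the
probability density on $\R$ proportional to $(1-|z|)_+^\kappa$. Put
$\phi^*(z)=\sup_s\phi(z+s)e^{-\lambda|s|^r}$. If $a=1-|z|\ge\eta^{1/\kappa}$, then
\[ (a+|s|)^\kappa e^{-\lambda|s|^r}\le a^\kappa e^{\kappa|s|/a-\lambda|s|^r}
\le a^\kappa e^{O(\eta/a^\kappa)}\le a^\kappa+O(\eta). \]
For smaller $a$ we get $\phi^*(z)\lesssim\eta$ by monotonicity. For $|z|\ge2$ only
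$|s|\ge|z|-1$ matters, and $\phi(z+s)\lesssim|s|^\kappa$, so
$\phi^*(z)\lesssim\eta e^{-(|z|-1)^r/2}$. Thus $\int\phi^*\le1+O(\eta)$.
Let $P=\phi^{\otimes n}$ and $P^*(z)=\sup_{\|s\|_r\le\eta}P(z+s)$. Then
$P^*\le e^{\eta n}(\phi^*)^{\otimes n}$, so $Z=\int P^*\le e^{C\eta n}$.

Take a Poisson process of intensity $1/Z$ on $\R^n\times(0,\infty)$. Keep $x\in W$
if exactly one point $(z,h)$ of the process has $h<P^*(z-x)$, and this point also
has $h<P(z-x)$. This happens with probability $1/(eZ)$. Suppose that $x$ and $y$ are
kept and $\|x-y\|_r\le\eta$. Since $P(z-y)\le P^*(z-x)$, the same point $(z,h)$
serves both. Hence $\|x-z\|_\infty\le1$ and $\|y-z\|_\infty\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lpn}]
\emph{Upper bounds.} The choice $S=\R^n$ gives $D_p(n,\e)\le n^{|1/2-1/p|}$, which
suffices if $\e n<4$. So let $\e n\ge4$, and let $\eta$ be a small constant multiple
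of $\e$. Start from the grid $(2^{-J}\Z\cap[0,1))^n$ and apply Claim~\ref{cl:delete}
successively with $\delta=2^{-j}$, $0\le j\le J+\log_2n$. The resulting set $W$
satisfies $\|x-y\|_\infty\le(4/\eta)\|x-y\|_r$ for all $x,y\in W$.
Let $a=2^{-J}/(4n)$ and $S=\{\sum_{i\ge0}a^ix_i:x_i\in W\}$.
The first nonzero term of a difference of two such series dominates the rest, so
$\|s\|_\infty\lesssim\|s\|_r/\e$ for all $s\in S-S$. By H\"older's inequality,
\[ \|s\|_r\le\|s\|_q\lesssim\e^{-(1-r/q)}\|s\|_r,\qquad q=\max\{p,2\}, \]
which is the required distortion. Finally $\dim_H(S)=\log|W|/\log(1/a)\ge(1-\e)n$
for large $J$.

\emph{Lower bounds.} We may assume that $p\ne2$, $\e$ is small and $n$ is large.
Let $\dim_H(S)\ge(1-\e)n$, and let $f:S\to\ell_2$ satisfy
$\|x-y\|_p/D\le|f(x)-f(y)|\le\|x-y\|_p$. For arbitrarily small $a$, some unit cube
contains a set $V\subset S$ with $|V|\ge a^{-(1-2\e)n}$ that is $2a$-separated in
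$\ell_\infty^n$. Apply Claim~\ref{cl:segments} with $b=1$ and $\delta=3\e$, and put
$U=U_w$ and $R=w\lfloor1/(6\e)\rfloor$. Redefine $f$ on $U$ by its value at an
$\ell_\infty$-nearest point of $V$. Then
\[ (\|x-y\|_p-2w)/D\le|f(x)-f(y)|\le\|x-y\|_p+2w\qquad(x,y\in U). \]

For $h>0$ consider the continuous-time chain on $U$ that attempts each of the moves
$x\to x\pm he_i$ at rate $1$, and performs the move if the whole segment lies in $U$.
It is reversible for the uniform measure, from which we start it. Let $\mathcal E_h$
be its Dirichlet form and $\Delta_h(\tau)=\E|f(X_\tau)-f(X_0)|^2$. The spectral
theorem gives $\Delta_h(\tau)\asymp\inf_\varphi(\E|f-\varphi|^2+\tau\mathcal E_h(\varphi))$,
as well as the first inequality in
\begin{equation}\label{eq:spectral}
\Delta_h(T\tau)\le\max\{T,1\}\Delta_h(\tau),\qquad
\Delta_R(\tau)\lesssim\Delta_h(\tau R^2/h^2)\quad\text{if }R/h\in\mathbb N.
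\end{equation}
The second holds because subdividing segments gives $\mathcal E_R\le(R/h)^2\mathcal E_h$.

Take $h=R$ and $1/n\le\tau\le1/8$. The numbers $N_i$ of attempts in the coordinates
up to time $\tau$ are independent Poisson variables of mean $2\tau$. Let $N$ count the
coordinates having exactly one attempt, that attempt being successful. By
Claim~\ref{cl:segments} at least half of the attempts succeed on average, so
$\E N\ge n\tau-4n\tau^2\ge n\tau/2$. Also $\E N^2\le6(n\tau)^2$. By the Paley--Zygmund
inequality, $N\ge n\tau/4$ with probability $\gtrsim1$. Hence
\begin{equation}\label{eq:far}
\Delta_R(\tau)\gtrsim\tau^{2/p}R^2/D^2\qquad\text{provided that }\tau^{1/p}R\ge16w.
\end{equation}

If $p<2$, let $\tau=\max\{\e^p,1/n\}$. Since
$\E(\frac1n\sum_iN_i^p)^2\lesssim\tau^2$ and $w\lesssim\tau^{1/p}R$, we have
$\Delta_R(\tau)\lesssim\tau^{2/p}R^2$. By~\eqref{eq:far} and~\eqref{eq:spectral},
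$R^2/D^2\lesssim\Delta_R(1/8)\lesssim\tau^{2/p-1}R^2$, so $D\gtrsim\tau^{1/2-1/p}$.

If $2<p<\infty$, let $\tau=\max\{(w/R)^2,1/n\}$. Since $\Delta_w(1)\lesssim w^2$,
\eqref{eq:spectral} gives $\Delta_R(\tau)\lesssim\tau R^2$, and~\eqref{eq:far} gives
$D\gtrsim\tau^{1/p-1/2}$.

If $p=\infty$, let $T=\lceil\log n\rceil$ and $h=w/T$. The maximum of $n$ Poisson
variables of mean $2T$ has second moment $O(T^2)$, so $\Delta_h(T)\lesssim w^2$.
Therefore $R^2/D^2\lesssim\Delta_R(1/n)\lesssim w^2+R^2T/n$.
\end{proof}

\section*{Proof of Theorem~\ref{thm:main}(b)}

The letters $g,g',g''$ denote standard Gaussian vectors, and
$\nm{\xi}=(\E|\xi|^2)^{1/2}$. We use Bessel's inequality
$\hs{\E[\xi\otimes g]}\le\nm{\xi}$ and three standard facts; see~\cite{Led}.
The Poincar\'e inequality says that
$\E|\varphi(g)-\E\varphi(g)|^2\le\E\hs{\nabla\varphi(g)}^2$.
Gaussian concentration gives $\E\dist(g,E)^2\lesssim\log(2/\PP(g\in E))$.
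By Talagrand's transport inequality~\cite{Tal}, a random vector $\xi$ whose density
with respect to the law of $g$ is at most $e^\delta$ can be coupled with $g$ so that
$\E|\xi-g|^2\le2\delta$.

Let $m$ be a large integer, and put
\[ k=\lceil m^{p/(p+2)}\rceil,\qquad d=m/k,\qquad
\Lambda=C_1(km)^{1/p}/\sqrt m,\qquad\sigma_j=m^{-20j}. \]
Then $\Lambda/\sqrt k\asymp k^{-\gamma}$. The hypothesis $p\le1+\sqrt5$ is used only
through its consequence $(km)^{1/p}\ge\sqrt m$. For a suitable $C_1$ we thus have
$\Lambda\ge1$, and there are orthogonal matrices $O_1,\dots,O_k$ with
\begin{equation}\label{eq:chevet}
\Bigl(\sum_{j=1}^k\|O_jt\|_p^p\Bigr)^{1/p}\le\Lambda|t|\qquad(t\in\R^m).
\end{equation}
Indeed, by Chevet's inequality~\cite{LT} a Gaussian $km\times m$ matrix has expected
$\ell_2\to\ell_p$ norm $O(\sqrt m+(km)^{1/p})$. Write its square blocks in polar form
$O_jP_j$. The factors are independent, and $\E P_j$ is a multiple of the identity of
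order $\sqrt m$. So~\eqref{eq:chevet} follows from Jensen's inequality.

Let $\Omega_j=\{\pm1\}^m\times(\sigma_{j+1}\Z\cap[0,\sigma_j))^m$, and let $\mu$ be the
uniform probability measure on $Z=[0,1)^m\times\Omega_1\times\dots\times\Omega_k$.
We write points as $x=(t,\omega)$ with $\omega_j=(u_j,v_j)$, and regard $u_j$ as a
diagonal matrix. Let $\iota_j:\ell_p^m\to\ell_p^{2m}$ apply the $1$-Lipschitz map
$z\mapsto\frac{\sigma_j}{2\pi}\bigl(\cos\frac{2\pi z}{\sigma_j},\sin\frac{2\pi z}{\sigma_j}\bigr)$
to each coordinate. For all $t\in\R^m$ define
\[ z_j(x)=u_jO_jt+v_j,\qquad
\Phi_j(x)=\bigl(\iota_1(z_1(x)),\dots,\iota_j(z_j(x)),0,\dots,0\bigr)\in\ell_p^{2km}. \]
The example will be built from $\Phi_k(Z)$.

Fix a finite-dimensional Hilbert space $H$ and a $1$-Lipschitz map
$f:\ell_p^{2km}\to H$. Put $F_j=f\circ\Phi_j/\Lambda$ for $0\le j\le k$.
By~\eqref{eq:chevet}, $F_j$ is $1$-Lipschitz in $t$. It depends only on
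$t,\omega_1,\dots,\omega_j$, and $|F_j-F_{j-1}|\le\sqrt m\sigma_j$.
Call $(t,\omega)$ \emph{$j$-flat} if there is a linear map $M:\R^m\to H$ with
$\|M\|\le2$ such that
\[ \nm{F_j(t+sg,\omega)-F_j(t,\omega)-sMg}\le C_0s\sqrt d
\qquad\text{for both }s=\sigma_j/m^2\text{ and }s=m\sigma_j. \]

\begin{claim}\label{cl:flat}
The following holds if $C_0$ is large enough. Let $\Sigma\subset Z$ have
$\mu(\Sigma)\ge e^{-2m}$, and let $I\subset\{1,\dots,k\}$ have $|I|\ge k/2$.
Then some point of $\Sigma$ is $j$-flat for some $j\in I$.
\end{claim}

\begin{proof}
The idea is to compress $\Sigma$ as much as possible by maps $t\mapsto t-A^*F_j$.
At a level where little further compression is possible, $F_j$ must be nearly affine.

\emph{Step 1: choice of the level.} Let $r_j=m^4\sigma_{j+1}$. For a linear map
$A:\R^m\to H$ with $\|A\|\le\frac12$, let $\Delta_j(A)$ be the supremum of
\[ \frac{|\Omega_1|\cdots|\Omega_j|}{\vol(Q)}\;
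\mu\bigl(t-A^*F_j(t,\omega)\in Q,\ (\omega_1,\dots,\omega_j)=\bar\omega\ \big|\ \Sigma\bigr) \]
over all $\bar\omega$ and all axis-parallel cubes $Q$ of side $r_j$. Put
\[ \mathcal P_j=\sup_{\|A\|\le1/2}\bigl(\log\Delta_j(A)-2\hs A^2\bigr). \]
Taking $A=0$ gives $\mathcal P_0\ge0$. For fixed $\omega$, the map
$t\mapsto t-A^*F_j(t,\omega)$ is a bijection of $\R^m$ with $2$-Lipschitz inverse, so
$\mathcal P_k\le3m$. If $t-A^*F_{j-1}$ lies in a cube of side $r_{j-1}$, then
$t-A^*F_j$ lies in the concentric cube of side $(1+1/m)r_{j-1}$, which is tiled by
cubes of side $r_j$. Averaging over these cubes and over $\omega_j$ gives
$\mathcal P_j\ge\mathcal P_{j-1}-1$. The nonnegative numbers
$\mathcal P_j-\mathcal P_{j-1}+1$ have sum at most $4m$, so some $j\in I$ satisfies
$\mathcal P_{j-1}-1\ge\mathcal P_j-8d$.

Fix $A,Q,\bar\omega$ that attain $\mathcal P_{j-1}$ up to an error of $1$. Let
$x=(t,\omega)$ be a $\mu$-random point of $\Sigma$, conditioned on
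$t-A^*F_{j-1}(x)\in Q$ and $(\omega_1,\dots,\omega_{j-1})=\bar\omega$. Let $U$ be
independent of $x$ and uniform in $[0,r_j]^m$, and put
\[ a=\omega_j,\qquad L=\mathrm{Id}+4A^*A,\qquad y=L(t-A^*F_j(x)),\qquad Y=y+LU. \]
Note that $\mathrm{Id}\preceq L\preceq2\,\mathrm{Id}$, and that $|Y-y|\le2s_0$, where
$s_0=\sqrt m\,r_j$. For each value of $a$, the map $t\mapsto y$ is a bijection of
$\R^m$. So $F_j=G_a(y)$ for a map $G_a:\R^m\to H$, and both $G_a$ and $G_a\circ L$ are
$2$-Lipschitz. Suppose that $\|A+B\|\le\frac12$. The definition of $\Delta_j(A+B)$ and
the choice of $j$ show that the pair $(Y-LB^*G_a(y),a)$ has density at most
\begin{equation}\label{eq:density}
q_0\exp\bigl(4\langle A,B\rangle+2\hs B^2\bigr),\qquad\text{where }
q_0=\frac{e^{8d}}{\det L\cdot\vol(Q)\cdot|\Omega_j|},
\end{equation}
with respect to the product of Lebesgue measure and counting measure.

\emph{Step 2: the smoothed gradient is nearly constant.}
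Let $s_0\le s\le m\sigma_j$ and $c=Y+sg$, with $g$ independent of $(x,U)$.
By~\eqref{eq:density} with $B=0$, the pair $(c,a)$ has a density $q\le q_0$. Put
$\delta=1+\log(q_0/q(c,a))$. Then $\E\delta\lesssim d$. To see this, bound the entropy
of $L^{-1}c$ by its cross-entropy with the density proportional to
$\exp(-m\dist_{\ell_1}(\cdot,Q)/r_{j-1})$. The normalizing constant is at most
$e^2\vol(Q)$, and $\E\dist_{\ell_1}(L^{-1}c,Q)\lesssim m^2\sigma_j$. So this entropy is
at most $\log\vol(Q)+O(1)$, whence $\E\delta\le8d+O(1)$.

Condition on $(c,a)$. The density of $(Y-c)/s$ with respect to the standard Gaussian
measure is at most $e^\delta$. By Talagrand's inequality there is a Gaussian vector
$g'$, independent of $(c,a)$, with
\begin{equation}\label{eq:couple}
\E\bigl[\,|Y-c-sg'|^2+|y-c-sg'|^2\ \big|\ c,a\bigr]\lesssim s^2\delta .
\end{equation}
Until~\eqref{eq:grad}, expectations are conditional on $(c,a)$. Let
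$\bar G=\E G_a(c+sg')$ and $\Gamma=(G_a(c+sg')-\bar G)/s$, and define
\[ M_s(c)=\E[\Gamma\otimes g']=\E\nabla G_a(c+sg'). \]
Then $\|M_s(c)L\|\le2$. Fix $B$ with $\|A+B\|\le\frac12$, and put
$W=LB^*(G_a(y)-\bar G)$. Integrate the density bounded in~\eqref{eq:density} against
the Gaussian kernel of covariance $s^2\mathrm{Id}$ centered at $c-LB^*\bar G$. This gives
\[ q(c,a)\,\E\exp\Bigl(\frac{\langle Y-c,W\rangle-|W|^2/2}{s^2}\Bigr)
\le q_0\exp\bigl(4\langle A,B\rangle+2\hs B^2\bigr). \]
By~\eqref{eq:couple} we can write $(Y-c)/s=g'+e$ and $W/s=LB^*(\Gamma+e')$, with
$\E|e|^2+\E|e'|^2\lesssim\delta$. We have $\|B\|\le1$ and
\[ \E\langle g',LB^*\Gamma\rangle=\langle B,M_s(c)L\rangle,\qquad
\E|BLg'|^2\lesssim\hs B^2,\qquad\E|LB^*\Gamma|^2\lesssim\hs B^2, \]
the last by the Poincar\'e inequality. So the inequalities of Jensen and
Cauchy--Schwarz yield
\[ \langle B,M_s(c)L-4A\rangle\lesssim\hs B^2+\delta. \]
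Take $B=\kappa(M_s(c)L-4A)$, where $\kappa\le\frac14$ is a small constant. This is
allowed, since $A+B$ is a convex combination of $A$ and $M_s(c)L/4$. Writing
$M=4AL^{-1}$, so that $\|M\|\le2$, we obtain
\begin{equation}\label{eq:grad}
\hs{M_s(c)-M}^2\lesssim\delta .
\end{equation}

\emph{Step 3: from gradients to increments.} The pair $(c+sg',a)$ has the same law as
$(Y+\sqrt2sg,a)$. Hence~\eqref{eq:couple} has the following consequence. If
$2s_0\le s\le m\sigma_j$ and the functions $\varphi_a$ are $\lambda$-Lipschitz, then
\begin{equation}\label{eq:transfer}
\nm{\varphi_a(y)},\ \ \nm{\varphi_a(y+sg)}\ \text{ and }\ \nm{\varphi_a(Y+sg)}
\ \text{ differ by }O(\lambda s\sqrt d).
\end{equation}
For $z\in\R^m$ put $K_a(z)=G_a(z)-Mz$ and $\chi_s(z)=\hs{M_s(z)-M}$, and let
$\osc_s(z)$ be the standard deviation of $K_a(z+sg)$, for fixed $a$. The functions $K_a$
and $\osc_s$ are $4$-Lipschitz, and $\chi_s$ is $(2/s)$-Lipschitz by Bessel's
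inequality. Let $4s_0\le s\le m\sigma_j$ and $s'=\sqrt3s/2$. The law of total variance
and the Poincar\'e inequality, followed by~\eqref{eq:grad} and~\eqref{eq:transfer}, give
\[ \nm{\osc_s(y)}\le\nm{\osc_{s/2}(y+s'g)}+s\nm{\chi_{s/2}(y+s'g)}
\le\nm{\osc_{s/2}(y)}+O(s\sqrt d). \]
Iterate down to a scale below $4s_0$, where $\osc\lesssim s_0\sqrt m=m^{-15}\sigma_j$.
We get $\nm{\osc_s(y)}\lesssim s\sqrt d$, and so $\nm{\osc_s(c)}\lesssim s\sqrt d$,
whenever $\sigma_j/m^3\le s\le m\sigma_j$.

Let $g''$ be independent of everything else. By~\eqref{eq:couple} and the last bound,
the three vectors $K_a(y)$, $K_a(c+sg')$ and $K_a(c+sg'')$ are within $O(s\sqrt d)$ of
each other in $L_2$. Since $c+sg''=Y+s(g+g'')$, replacing $s$ by $s/\sqrt2$ gives
\[ \nm{K_a(y+sg)-K_a(y)}\lesssim s\sqrt d\qquad(\sigma_j/m^2\le s\le m\sigma_j). \]
The choice of $L$ gives the identity $t=L^{-1}y+A^*G_a(y)=y+A^*K_a(y)$. Write
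$\xi=K_a(y+sg)-K_a(y)$. Then $y+sg$ corresponds to $t+sg+A^*\xi$, where $F_j$ takes the
value $F_j(x)+sMg+\xi$. Therefore $|F_j(t+sg,\omega)-F_j(t,\omega)-sMg|\le2|\xi|$.
Adding the normalized second moments for the two values of $s$ shows that some value of
$x$ is $j$-flat.
\end{proof}

\begin{claim}\label{cl:pair}
If $\mu(\Sigma)\ge e^{-m}$, then there are $x_1,x_2\in\Sigma$ with
$\|\Phi_k(x_1)-\Phi_k(x_2)\|_p\ge\sigma_{k+1}$ and
\[ |f(\Phi_k(x_1))-f(\Phi_k(x_2))|\lesssim k^{-\gamma}\|\Phi_k(x_1)-\Phi_k(x_2)\|_p . \]
\end{claim}

\begin{proof}
We show that flatness for many sign patterns $u_j$ forces $f$ to vary slowly in $z_j$,
and then change one coordinate of $z_j$.

\emph{Step 1: many flat points in one cell.} Classify the points of $\Sigma$ by the set
of levels at which they are flat. Some class $\Sigma'$ has measure at least
$2^{-k}e^{-m}\ge e^{-2m}$. By Claim~\ref{cl:flat}, its points are flat at more than $k/2$
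levels. A \emph{$j$-cell} is a subset of $Z$ obtained by fixing $\omega_1,\dots,\omega_j$
and the cube of the grid $\sigma_{j+1}\Z^m$ that contains $t$. The proportion of
$j$-cells that meet $\Sigma'$ is nonincreasing in $j$ and at least $e^{-2m}$. So there are
a flat level $j$ and a $(j-1)$-cell in which a proportion at least $e^{-4d}$ of the
$j$-cells meet $\Sigma'$. Discard the part of $\Sigma'$ outside this $(j-1)$-cell, and
let $Q$ be its cube. Rescale all lengths so that $\sigma_j=1$, and put $s=m^{-2}$.

If $M$ witnesses the flatness of $(t,\omega)\in\Sigma'$, then by Bessel's inequality
$M$ is within $O(\sqrt d)$ of $\E[F_j(t+mg,\omega)\otimes g]/m$ in Hilbert--Schmidt norm.
The latter matrix varies by $O(1/\sqrt m)$ over the $(j-1)$-cell. So, with a larger
constant, a single $M$ serves all the points of $\Sigma'$.

For $(t,z)\in\R^{2m}$, let $F(t,z)$ be $F_j$ with $z_j(x)$ replaced by $z$, and put
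$\Psi(t,z)=F(t,z)-Mt$. In the variable $z$, the map $\Psi$ is $\Z^m$-periodic and
$(1/\Lambda)$-Lipschitz for the $\ell_p$ norm. Since $\Lambda\ge1$, it is
$O(1)$-Lipschitz on Euclidean $\R^{2m}$. For $u\in\{\pm1\}^m$ let $J_ut=(t,uO_jt)$.
Let $E_u$ be the set of points $(t,uO_jt+v+v')$ such that
$v'\in[0,m^{-20})^m+\Z^m$ and the $j$-cell determined by $t\in Q$ and $(u,v)$ meets
$\Sigma'$. The volume of $E_u\cap(Q\times[0,1)^m)$ is at least $e^{-4d}$ on average over
$u$. Modulo $\{0\}\times\Z^m$, each point of $E_u$ is within $m^{-19}$ of $(t,z_j(x))$ for
some $x=(t,\omega)\in\Sigma'$ with $u_j=u$. Hence flatness gives
\begin{equation}\label{eq:slice}
\nm{\Psi(q+sJ_ug)-\Psi(q)}\lesssim s\sqrt d+\dist(q,E_u)\qquad(q\in\R^{2m}).
\end{equation}

\emph{Step 2: small variance in all directions.} The matrix $J_uJ_u^*/2$ is an orthogonal
projection. Let $\zeta_u$ be a centered Gaussian vector with covariance
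$4s^2\mathrm{Id}-s^2J_uJ_u^*$. Its $t$-component has covariance $3s^2\mathrm{Id}$ for every
$u$. Let $\vartheta(c)$ be the average over $u$ of $\PP(c+\zeta_u\in E_u)$. The integral
of $\vartheta$ over $\R^m\times[0,1)^m$ is at least $e^{-4d}$. At least half of it comes
from $t\in Q+[-\frac1m,\frac1m]^m$, a set of volume at most $e^2$. As $d$ is large, there
is $t_0$ such that
\[ V=\{z\in[0,1)^m:\ \vartheta(t_0,z)\ge e^{-5d}\}\quad\text{satisfies}\quad\vol(V)\ge e^{-5d}. \]
Let $\bar\Psi(z)$ and $\osc(z)$ be the mean and the standard deviation of $\Psi$ under the
Gaussian measure with center $(t_0,z)$ and covariance $4s^2\mathrm{Id}$. We claim that
\begin{equation}\label{eq:osc}
\osc(z)\lesssim s\sqrt d\qquad(z\in V).
\end{equation}

Fix $z\in V$ and $c=(t_0,z)$. The set
$\mathcal U(z)=\{u:\PP(c+\zeta_u\in E_u)\ge e^{-6d}\}$ has density at least $e^{-6d}$ in
$\{\pm1\}^m$. For $u\in\mathcal U(z)$, concentration and~\eqref{eq:slice} give
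\begin{equation}\label{eq:near}
\nm{\dist(c+\zeta_u,E_u)}+\nm{\Psi(c+\zeta_u+sJ_ug)-\Psi(c+\zeta_u)}\lesssim s\sqrt d .
\end{equation}
Take $\zeta_u,g,g'$ independent. The vectors $\xi=\zeta_u+sJ_ug$ and
$\xi'=\zeta_u+sJ_ug'$ have covariance $4s^2\mathrm{Id}$ and cross-covariance $4s^2T$, where
$T=\mathrm{Id}-J_uJ_u^*/4$. Identify the Wiener chaos components of $\Psi(c+2s\,\cdot)$
isometrically with symmetric tensors $\Psi_n\in(\R^{2m})^{\otimes n}\otimes H$. Define a
positive semidefinite matrix $\Xi$ by
$\tr(\Xi B)=\sum_{n\ge1}\langle\Psi_n,(B\otimes\mathrm{Id})\Psi_n\rangle$, where $B$ acts
on the first factor. Then $\tr\Xi=\osc(z)^2$. For a unit vector $e$ we have
$\langle\Xi e,e\rangle\le4s^2\E|\partial_e\Psi(c+\xi)|^2$, so $\|\Xi\|\lesssim s^2$.
Since $0\preceq T\preceq\mathrm{Id}$, we have $T^{\otimes n}\preceq T\otimes\mathrm{Id}$,
and~\eqref{eq:near} gives
\[ s^2d\gtrsim\E|\Psi(c+\xi)-\Psi(c+\xi')|^2
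=2\sum_{n\ge1}\langle\Psi_n,(\mathrm{Id}-T^{\otimes n})\Psi_n\rangle
\ge\tfrac12\tr(\Xi J_uJ_u^*). \]
Both diagonal blocks of $J_uJ_u^*$ are the identity. Hence
$\tr(\Xi J_uJ_u^*)=\tr\Xi+2\langle u,\beta\rangle$, where $\beta\in\R^m$ is the diagonal
of $O_j\Xi_{12}$, and $\Xi_{12}$ is the upper right block of $\Xi$. In particular
$|\beta|^2\le\hs\Xi^2\lesssim s^2\tr\Xi$. By Hoeffding's inequality, some
$u\in\mathcal U(z)$ has $\langle u,\beta\rangle\ge-4\sqrt d\,|\beta|$. Thus
$\tr\Xi\lesssim s^2d+s\sqrt{d\tr\Xi}$, which proves~\eqref{eq:osc}.

\emph{Step 3: a long segment.} Put $R=s\sqrt m$ and $b=20R/k$. Since $m\le k^{1+2/p}$,
\[ bm^{1/p}/\Lambda\lesssim R/\sqrt k=s\sqrt d. \]
So moving $z$ by at most $2b$ in $\ell_\infty^m$ changes $\bar\Psi$ and $\osc$ by
$O(s\sqrt d)$. Choose a finite $V_0\subset V$ with $V\subset V_0+(-b,b)^m$. The set
$V_0+(-2b,2b)^m$ has volume at most $e$. So Claim~\ref{cl:segments} applies to $V_0$ on
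the interval $[b,2b]$ with $\delta=9/k$. It yields a set $U=V_0+(-w,w)^m$, $w\le2b$, in
which $[z,z+Re_i]\subset U$ for at least half of the pairs $(z,i)$. By~\eqref{eq:osc} and
Bessel's inequality, $\hs{\nabla\bar\Psi}\le\osc/(2s)\lesssim\sqrt d$ on $U$. Integrating
along the segments gives
\[ \E_{z,i}\bigl[|\bar\Psi(z+Re_i)-\bar\Psi(z)|^2\,\mathbf 1_{[z,z+Re_i]\subset U}\bigr]
\lesssim R^2d/m=s^2d. \]
Consequently there are $i$ and $z^1,z^2\in V$ with $|z^2_i-z^1_i-R|\le4b$ and
$|\bar\Psi(z^1)-\bar\Psi(z^2)|\lesssim s\sqrt d$.

For $l=1,2$ pick $u^l\in\mathcal U(z^l)$ and let $q_l=(t_0,z^l)+\zeta_{u^l}$, coupled so
that $q_1$ and $q_2$ have the same $t$-component. By~\eqref{eq:osc} and~\eqref{eq:near},
the quantities $\dist(q_l,E_{u^l})$ and $|\Psi(q_l)-\bar\Psi(z^l)|$ are $O(s\sqrt d)$ in
$L_2$. So is the $i$-th $z$-coordinate of $\zeta_{u^l}$. Fix an outcome for which all six
are $O(s\sqrt d)$. Then $|F(q_1)-F(q_2)|=|\Psi(q_1)-\Psi(q_2)|\lesssim s\sqrt d$.
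Pass from $q_l$ to a nearby point of $E_{u^l}$, and from there to a point $x_l\in\Sigma'$.
Since $|F_k-F_j|\le m^{-19}$, we get
\[ |f(\Phi_k(x_1))-f(\Phi_k(x_2))|\lesssim\Lambda s\sqrt d=\Lambda R/\sqrt k\asymp k^{-\gamma}R. \]
The $i$-th coordinates of $z_j(x_1)$ and $z_j(x_2)$ differ modulo $1$ by
$R+O(R/\sqrt k)$. Hence $\|\Phi_k(x_1)-\Phi_k(x_2)\|_p\ge R/2\ge\sigma_{j+1}\ge\sigma_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $Z_0$ be the set of $(t,\omega)\in Z$ with $t\in\sigma_{k+2}\Z^m$, and let
\[ X_0=\{(\Phi_k(x),\sigma_{k+2}e_x):x\in Z_0\}\subset\ell_p^{2km}\oplus_p\ell_p(Z_0). \]
Its size $N=|Z_0|$ satisfies $\log N\asymp km\log m$. We first show that every
$S_0\subset X_0$ with $|S_0|\ge e^{-m}N$ has $c_2(S_0)\gtrsim k^\gamma$.
By~\cite{NPSS}, a Hilbert-valued Lipschitz map on a subset of $\ell_p$, $p\ge2$, extends to
all of $\ell_p$ with its Lipschitz constant multiplied by $O(\sqrt p)$. Extend and normalize
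an embedding of $S_0$. Apply Claim~\ref{cl:pair} to its restriction to $\ell_p^{2km}$, with
$\Sigma$ the union of the grid cubes of side $\sigma_{k+2}$ that correspond to $S_0$.
Moving $\Phi_k(x_1)$ and $\Phi_k(x_2)$ to points of $S_0$ costs
$O(\Lambda\sqrt m\sigma_{k+2})$. This is negligible compared with $k^{-\gamma}\sigma_{k+1}$,
and the assertion follows.

We may assume that $\e$ is small. Take the largest $m$ with $2\e\log N\le m$, so that
$k\asymp1/(\e\log(1/\e))$. For a sufficiently small $\lambda>0$ let
\[ X=\{(x_0,\lambda x_1,\lambda^2x_2,\dots):x_i\in X_0\}\subset\ell_p. \]
This is a compact set of dimension $\log N/\log(1/\lambda)$. Let $S\subset X$. If every finite
prefix is followed in $S$ by fewer than $N^{1-2\e}$ different symbols, then
$\dim_H(S)\le(1-2\e)\dim_H(X)$. Otherwise $S$ contains, with distortion at most $2$, a subset
of $X_0$ of size at least $N^{1-2\e}\ge e^{-m}N$, and so $c_2(S)\gtrsim k^\gamma$.
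Sequences of any fixed finite length give the finite examples in the same way.
\end{proof}

\begin{remark}
Three questions are left open. For $p>1+\sqrt5$, Theorems~\ref{thm:main}(a) and~\ref{thm:lpn}
only place the optimal exponent for compact subsets of $L_p$ between $1-\frac2p$ and
$1-\frac1p-\frac2{p^2}$. For $1\le p<2$ we prove no analogue of Theorem~\ref{thm:main}(a).
Finally, we do not know whether the logarithm in Theorem~\ref{thm:main}(b) can be removed.
\end{remark}

\end{document}
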